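\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{notation}[thrm]{Notation}
\newcommand{\G}{\boldsymbol{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sg}{\mathcal{U}}
\newcommand{\lap}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Det}{Det}

\begin{document}
\begin{abstract}
The conjecture of Garofalo and Vassilev is proved on every group of Heisenberg type: all positive solutions of the Yamabe equation are obtained from one explicit function by translations and dilations. No assumption is made on the group, or on the energy, symmetry or decay of the solution. It is also shown that there are no positive entire solutions in the whole subcritical range. The proof combines a divergence formula containing one free function with a Dirichlet problem of Monge--Amp\`ere type in the Siegel domain, whose Neumann data determine that function.
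\end{abstract}

\title[The Yamabe equation on groups of Heisenberg type]
{Maximal extensions and the Yamabe equation on groups of Heisenberg type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Every Yamabe type problem leads to the question of finding the positive solutions of the Yamabe equation on its flat model. On the Heisenberg group the solutions of finite energy were found by Jerison and Lee \cite{JL}. On the quaternionic Heisenberg group Ivanov, Minchev and Vassilev \cite{IMV1} determined the qc-Einstein structures conformal to the flat one. From this they derived the classification under an additional hypothesis, which they removed in \cite{IMV2,IMV3}. The octonionic case is due to Lin \cite{Lin}.

These are the groups of Iwasawa type. They form a small part of Kaplan's class of groups of Heisenberg type \cite{Ka,CDKR}, which contains one group for each Clifford module and allows centers of any dimension. Let $\G$ be a group in this class, with first layer of dimension $2n$, center of dimension $k\ge1$, homogeneous dimension $Q=2n+2k$ and sub-Laplacian $\triangle$. The Yamabe equation on $\G$ is
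\begin{equation}\label{e:Yamabe}
\triangle u=-u^{\frac{Q+2}{Q-2}},\qquad u>0 .
\end{equation}
Garofalo and Vassilev found an explicit solution on every such group \cite{GV1}. They conjectured that its translations and dilations are the only solutions of finite energy, and proved this for partially symmetric solutions on groups of Iwasawa type \cite{GV2}. Our first result settles the conjecture, and does so without the energy assumption.

\begin{thrm}\label{t:Yamabe}
Let $\G$ be any group of Heisenberg type and let $u$ be a smooth solution of \eqref{e:Yamabe} on $\G$. Then there is $\lambda>0$ such that, after a left translation,
\[
u(x,z)=\left(\frac{2n(Q-2)\lambda^2}{(\lambda^2+|x|^2)^2+16|z|^2}\right)^{\frac{Q-2}{4}}.
\]
\end{thrm}

Positive weak solutions of finite energy are smooth \cite{GV1,GV2}, so they are covered. Theorem~\ref{t:Yamabe} is the counterpart of the Euclidean theorem of Caffarelli, Gidas and Spruck \cite{CGS}. The same proof gives the counterpart of the Liouville theorem of Gidas and Spruck \cite{GS}.

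\begin{thrm}\label{t:Liouville}
Let $\G$ be any group of Heisenberg type and let $1<p<\frac{Q+2}{Q-2}$. Then the equation $\triangle u=-u^p$ has no smooth positive solution on $\G$.
\end{thrm}

On the Heisenberg group the energy assumption was removed by Catino, Li, Monticelli and Roncoroni \cite{CLMR} in dimension three. After the partial results of \cite{CLMR,FV}, it was removed in higher dimensions by J.~Li \cite{Li} and by Li, Liu and Ma \cite{LLM}. Li and Shi \cite{LS} treated the quaternionic Heisenberg group. Theorem~\ref{t:Liouville} for the Heisenberg group is due to Ma and Ou \cite{MO}; for the quaternionic case see the references in \cite{Lin}. On a general group of Heisenberg type, Q.~Yang \cite{QY} found the best constant in the $L^2$ Folland--Stein inequality by the method of Frank and Lieb \cite{FL}, and Z.~Yang \cite{ZY} determined the extremals and proved their stability. These results concern minimizers only. To our knowledge the conjecture itself was open on every group which is not of Iwasawa type.

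The identities of \cite{JL,IMV2,IMV3,Lin} show that a certain trace-free part of the horizontal Hessian of $u^{-4/(Q-2)}$ vanishes. In the quaternionic case this is the qc-Einstein condition of \cite{IMV1}. The computations depend on the $J^2$-condition of \cite{CDKR}, which fails outside the Iwasawa class. We avoid the horizontal Hessian altogether. To the $k$ vertical derivatives $g_1,\dots,g_k$ of $u$ we adjoin an \emph{arbitrary} function $g_0$. For $\triangle u=-F(u)$, with $F(u)$ a multiple of $u^p$, Proposition~\ref{p:div} gives a formula of the shape
\begin{equation}\label{e:shape}
\text{divergence}=u^{1-p}\Big[\Q+\frac1n\big(MH-|S|^2\big)\Big]-c\,\big(n|g|^2+2g_0F(u)\big).
\end{equation}
Here $c>0$, $\Q$ is a sum of squares, and $M,H,S$ depend affinely on $g_0$. We then need a $g_0$ for which $MH\ge|S|^2$ pointwise while $n|g|^2+2g_0F(u)$ has non-positive integral.

The main point of the paper is that such a function exists (Theorem~\ref{t:g0}). The group is the boundary of a Siegel domain, on which there is a natural quadratic operator $\Det$ of Monge--Amp\`ere type. Roughly speaking, we extend $u$ by solving $\Det A=0$ and take for $g_0$ the normal derivative of $A$. The integral condition holds because $\Det$ is a divergence. The pointwise condition holds because $A$ turns out to be a supersolution of an extension of the equation for $u$. In the actual proof we use uniformly elliptic approximations and pass to the limit only on the boundary.

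Several ideas come from earlier work. On the Heisenberg group, Liao and Zhou \cite{LZ} and Xu and Yang \cite{XY} study singular solutions through plurisubharmonic extensions to the Siegel domain. Lemma~\ref{l:comm} is the part of their commutation identity which survives on a general group. Their extensions come from a semilinear equation, whereas ours is modelled on the maximal extension of Bedford and Taylor \cite{BT}. Its supersolution property is analogous to that of convex envelopes \cite{ALL}, and $MH\ge|S|^2$ is analogous to Brendle's inequality for the inscribed radius \cite{Br}. To dispense with finite energy we follow the strategy of J.~Li \cite{Li}, see also \cite{LS}: the standard solutions are isolated, so any other solution carries a definite amount of $\Q$ wherever it concentrates.

\textbf{Organization of the paper}: Section 2 describes the group and its Siegel domain. The function $g_0$ is constructed in Section 3. Section 4 contains the divergence formula, its case of equality and its localization. In Section 5 we show that the standard solutions are isolated. Both theorems are proved in the last section.

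\begin{notation}\label{n:notation}
\begin{enumerate}[a)]
\item We put $\kappa=\frac{Q-2}2=n+k-1$ and $p_*=1+\frac2\kappa$. Throughout, $1<p\le p_*$ and $s=\frac2{p-1}$. Thus $p\le3$ and $s\ge\kappa$.
\item After multiplying $u$ by a constant, a \emph{solution} will mean a smooth function on $\G$ with
\begin{equation}\label{e:main}
\triangle u=-F(u),\qquad F(u)=n\kappa\,u^p,\qquad u>0 .
\end{equation}
\item The indices $\alpha,\beta$ run from $1$ to $k$, and $\mu,\nu$ run from $0$ to $k$.
\item The symbols $\nabla,\dv,\triangle$ denote horizontal operators on $\G$. The symbols $\nabla_x,\nabla_W,\Delta_x,\Delta_W,\Delta$ denote Euclidean ones.
\end{enumerate}
\end{notation}

\section{Groups of Heisenberg type and the Siegel domain}

\subsection{The group}
Let $J_1,\dots,J_k$ be skew-symmetric endomorphisms of $\R^{2n}$ with $J_\alpha J_\beta+J_\beta J_\alpha=-2\delta_{\alpha\beta}$. The group $\G$ is $\R^{2n}\times\R^k$ with the product
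\[
(x,z)\circ(x',z')=\big(x+x',\ (z_\alpha+z'_\alpha+\tfrac12\la J_\alpha x,x'\ra)_\alpha\big).
\]
The left invariant vector fields are $T_\alpha=\partial_{z_\alpha}$ and $X_i=\partial_{x_i}+\frac12\sum_\alpha(J_\alpha x)_iT_\alpha$, and $\nabla=(X_1,\dots,X_{2n})$, $\triangle=\sum X_i^2$. Since $[X_i,X_j]=\sum_\alpha (J_\alpha)_{ji}T_\alpha$, we have
\begin{equation}\label{e:divJ}
\dv(J_\alpha\nabla f)=-n\,T_\alpha f .
\end{equation}
We set $\gamma_0=\mathrm{Id}$, $\gamma_\alpha=J_\alpha$, and $\gamma_c=\sum c_\mu\gamma_\mu$ for $c\in\R^{1+k}$. Similarly $J_c=\sum c_\alpha J_\alpha$ for $c\in\R^k$. The Clifford relations become
\begin{equation}\label{e:Cliff}
\gamma_\mu^t\gamma_\nu+\gamma_\nu^t\gamma_\mu=\gamma_\mu\gamma_\nu^t+\gamma_\nu\gamma_\mu^t=2\delta_{\mu\nu}.
\end{equation}
The dilations are $\delta_\rho(x,z)=(\rho x,\rho^2z)$. The gauge $|q|=(|x|^4/16+|z|^2)^{1/4}$ of $q=(x,z)$ defines a left invariant distance $d$, see \cite{Cy}. Its balls are denoted by $B_\rho(q)$, and $B_\rho=B_\rho(0)$. If $u$ is a solution then so is each \emph{rescaling}
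\[
u^{q,\rho}(q')=\rho^s\,u(q\circ\delta_\rho q').
\]

We shall use the following standard facts. The fundamental solution of $-\triangle$ is a positive multiple of $|q|^{-2\kappa}$ \cite{Ka}. Non-negative harmonic functions on $\G$ are constant \cite{BLU}. Positive solutions of $\triangle w+cw=0$ with bounded $c$ satisfy the Harnack inequality \cite{CGL}. If $c$ is smooth, the interior $C^l$ norms of any solution $w$ are controlled by its $L^1$ norm, with constants depending on bounds for the derivatives of $c$; this follows from the subelliptic estimates of \cite{Fo}.

\begin{lemma}\label{l:local}
If $u$ is a solution and $u\le1$ on $B_1$, then on $B_{1/2}$ we have $u\ge u(0)/C$, and the partial derivatives of $u$ of order $l$ are bounded by $C_l\,u(0)$.
\end{lemma}
\begin{proof}
The function $v=u/u(0)$ solves $\triangle v=-cv^p$ with $0<c\le n\kappa$. By the Harnack inequality, with the bounded potential $F(u)/u$, it lies between two positive constants on $B_{3/4}$. Now iterate the subelliptic estimates.
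\end{proof}

In particular, a locally uniformly bounded sequence of solutions with $u_j(0)=1$ has a subsequence converging in $C^\infty_{loc}$ to a solution. We define the \emph{regularity scale} of a solution $u$ by
\[
r(q)=\min_{q'\in\G}\ \max\big\{d(q,q'),\ u(q')^{-1/s}\big\}.
\]
It is positive and $1$-Lipschitz, and $u\le r(q)^{-s}$ on $B_{r(q)}(q)$. Lemma~\ref{l:local} applied to $u^{q,r(q)}$ gives
\begin{equation}\label{e:r}
u\le r^{-s},\qquad|\nabla u|\le Cu\,r^{-1},\qquad|Tu|\le Cu\,r^{-2}.
\end{equation}
In place of the energy we shall use
\[
I(R)=\int_{B_R}r^{-2s-2}.
\]
We also need the following case of the doubling lemma of \cite{PQS}.

\begin{lemma}\label{l:doubling}
Let $u$ be a solution, $u(q)\ge\rho^{-s}$ and $K>0$. There are $q'\in\G$ and $\rho'\le\rho$ such that $d(q,q')\le2K\rho$, $u^{q',\rho'}(0)=1$ and $u^{q',\rho'}\le2^s$ on $B_K$.
\end{lemma}
\begin{proof}
Start with $q'=q$, and always put $\rho'=u(q')^{-1/s}$. If the last condition fails, move to a point within distance $K\rho'$ at which $\rho'$ is less than half as large. The total displacement is at most $2K\rho$. The process stops because $u$ is locally bounded.
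\end{proof}

\subsection{The Siegel domain}
Let $W=(t,z)\in\R^{1+k}$, $\partial_0=\partial_t$, $\partial_\alpha=\partial_{z_\alpha}$, and
\[
\Sg=\{(x,W)\in\R^{2n}\times\R^{1+k}:\ a>0\},\qquad a=t-\tfrac14|x|^2 .
\]
In the coordinates $(x,z,a)$ we have $\overline\Sg=\G\times[0,\infty)$, and we identify $\G$ with $\partial\Sg$. Left translations extend to $\overline\Sg$ by preserving $a$, and $\delta_\rho$ extends by multiplying $a$ by $\rho^2$. The fields $X_i$ extend to fields tangent to the level sets of $a$ and commuting with the $\partial_\mu$. In the coordinates $(x,W)$ they are the components of
\[
X=\nabla_x+\tfrac12\sum_\mu\gamma_\mu x\,\partial_\mu .
\]
Besides $\Delta_x$ and $\Delta_W$ we use the $\R^{2n}$-valued operator
\[
\D=\sum_\mu\gamma_\mu^t\nabla_x\partial_\mu .
\]
From \eqref{e:Cliff} we obtain
\begin{equation}\label{e:frame}
\sum_\mu\gamma_\mu^tX\partial_\mu=\D+\frac x2\,\Delta_W,\qquad
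\sum_iX_i^2-n\partial_t=\Delta_x+\la x,\D\ra+\frac{|x|^2}4\Delta_W .
\end{equation}
Hence the common kernel of $\Delta_x$, $\Delta_W$ and $\D$ is invariant under left translations and dilations. The operator
\[
\lap=\sum_iX_i^2+a\Delta_W=\Delta_x+\la x,\D\ra+t\Delta_W+n\partial_t
\]
is elliptic in $\Sg$ and reduces to $\triangle$ on the boundary.

\begin{lemma}\label{l:comm}
If $P$ is any of the operators $\Delta_x$, $\Delta_W$, $\D$, then $P\lap=(\lap+2\partial_t)P$.
\end{lemma}
\begin{proof}
We have $[\Delta_W,\lap]=2\partial_t\Delta_W$ and $[\Delta_x,\lap]=2\la\nabla_x,\D\ra=2\partial_t\Delta_x$. The operator $D=\sum\gamma_\mu^t\partial_\mu$ satisfies $D+D^t=2\partial_t$ and $DD^t=\Delta_W$, where $D^t=\sum\gamma_\mu\partial_\mu$. Since $\D=D\nabla_x$, it follows that $[\D,\lap]=(D^2+\Delta_W)\nabla_x=2\partial_t\D$.
\end{proof}

We define
\[
\Det A=\Delta_xA\,\Delta_WA-|\D A|^2 .
\]
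For $n=k=1$ this is a multiple of the complex Monge--Amp\`ere operator on $\mathbb C^2$.

\begin{lemma}\label{l:Det}
Let $A\in C^\infty(\overline\Sg)$, $u=A|_{\G}$ and $g=\nabla_WA$. For every $\varphi=\varphi(W)\in C_c^\infty(\R^{1+k})$,
\[
\int_\Sg\big(2\varphi\Det A+|\nabla_xA|^2\Delta_W\varphi\big)
=\int_{\G}\Big(\varphi\,\big(n|g|^2-2g_0\triangle u\big)-2\la J_{Tu}\nabla u,\nabla\varphi\ra-\varphi_t|\nabla u|^2\Big).
\]
\end{lemma}
\begin{proof}
Note that $\varphi$ has compact support in $\overline\Sg$. Put $\Xi=\nabla_xA$. By \eqref{e:Cliff},
\[
\sum_{\mu,\nu}\la\gamma_\mu^t\partial_\nu\Xi,\gamma_\nu^t\partial_\mu\Xi\ra=2\sum_\mu|\partial_\mu\Xi|^2-|\D A|^2 ,
\]
and therefore
\[
\sum_\mu\partial_\mu\dv_x(\gamma_\mu\gamma_g^t\Xi)=\la\Xi,\nabla_x\Delta_WA\ra+\la g,\nabla_W\Delta_xA\ra+2\sum_\mu|\partial_\mu\Xi|^2+\Det A .
\]
The first three terms on the right add up to $\frac12(\Delta_x|g|^2+\Delta_W|\Xi|^2)$. Thus, for $\zeta\in C_c^\infty(\Sg)$,
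\[
-2\int_\Sg\zeta\Det A=\int_\Sg\Big(|g|^2\Delta_x\zeta+|\Xi|^2\Delta_W\zeta-2\la\gamma_g^t\Xi,\D\zeta\ra\Big).
\]
Take $\zeta=\varphi\,\chi(a)$, where $\chi$ is non-decreasing, vanishes near $0$ and equals $1$ for $a\ge\delta$. Then
\begin{gather*}
\Delta_x\zeta=\varphi\big(\tfrac14|x|^2\chi''-n\chi'\big),\qquad
\Delta_W\zeta=\chi\Delta_W\varphi+2\varphi_t\chi'+\varphi\chi'',\\
-2\D\zeta=\chi'\gamma_{\nabla_W\varphi}^tx+\varphi\chi''x .
\end{gather*}
Using $XA=\Xi+\frac12\gamma_gx$ and $\gamma^t_{\nabla_W\varphi}x=2\varphi_tx-2X\varphi$, the last integrand becomes
\[
\chi|\Xi|^2\Delta_W\varphi+\chi''\varphi|XA|^2+\chi'\big(2\varphi_t|XA|^2-n\varphi|g|^2-2\la\gamma_g^tXA,X\varphi\ra\big).
\]
Integrate the term with $\chi''$ by parts in $a$ and let $\delta\to0$. The left-hand side of the asserted formula is then equal to
\[
\int_{\G}\Big(n\varphi|g|^2+2\varphi\la\nabla u,\nabla g_0\ra+2\la\gamma_g^t\nabla u,\nabla\varphi\ra-\varphi_t|\nabla u|^2\Big).
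\]
Since $\gamma_g^t=g_0-J_{Tu}$ on $\G$, an integration by parts in the second term finishes the proof.
\end{proof}

\section{The maximal extension and its normal derivative}

Given a solution $u$ and a function or distribution $g_0$ on $\G$, we set $g=(g_0,T_1u,\dots,T_ku)$ and
\begin{equation}\label{e:HSM}
H=\triangle u-ng_0,\qquad S=\sum_\mu\gamma_\mu^t\nabla g_\mu,\qquad M=-\triangle g_0-F'(u)g_0 .
\end{equation}
Fix $\zeta\in C_c^\infty(\{|W|<2\})$ with $0\le\zeta\le1$ and $\zeta=1$ for $|W|\le1$, and put $\varphi_R=\zeta(W/R^2)^2$. On $\G$ we have $|W|=|q|^2$, so $\varphi_R=1$ on $B_R$ and $\varphi_R=0$ outside $B_{2R}$. Moreover,
\begin{equation}\label{e:cutoff}
|\nabla\varphi_R|^2\le\frac C{R^2}\varphi_R,\qquad
|X_iX_j\varphi_R|+|\partial_t\varphi_R|\le\frac C{R^2},\qquad
|\Delta_W\varphi_R|\le\frac C{R^4}\varphi_{2R}.
\end{equation}
This section is devoted to the following Theorem.

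\begin{thrm}\label{t:g0}
Let $u$ be a bounded solution. There is $g_0\in L^\infty_{loc}(\G)$, with $\nabla g_0\in L^2_{loc}$, which has the following properties.
\begin{enumerate}[a)]
\item $-Cu\,r^{-2}\le g_0\le-F(u)/n$ almost everywhere.
\item $MH\ge|S|^2$ in the weak sense: for $0\le\psi\in C_c^\infty(\G)$,
\[
\int_{\G}\Big(\la\nabla g_0,\nabla(\psi H)\ra-F'(u)g_0\,\psi H\Big)\ge\int_{\G}\psi|S|^2 .
\]
\item For $R\ge r(0)$,
\[
\int_{\G}\varphi_R\big(n|g|^2+2g_0F(u)\big)\le2\int_{\G}\la J_{Tu}\nabla u,\nabla\varphi_R\ra+\frac C{R^2}\,I(4R).
\]
\end{enumerate}
The constant $C$ depends only on $\G$ and $p$.
\end{thrm}

\subsection{The Dirichlet problem}
Let $\Delta=\Delta_x+\Delta_W$ and $\mathbf dA=(\Delta_xA-\Delta_WA,\ 2\D A)\in\R^{1+2n}$, so that $4\Det A=(\Delta A)^2-|\mathbf dA|^2$. For $e\in\R^{1+2n}$ put
\[
\HH_e=\Delta-\la e,\mathbf d\ra .
\]
The symbol of $\mathbf d$ at $(\xi,\lambda)$ is $(|\xi|^2-|\lambda|^2,\,2\gamma_\lambda^t\xi)$, a vector of length $|\xi|^2+|\lambda|^2$. Hence the coefficient matrix of $\HH_e$ has eigenvalues in $[1-|e|,1+|e|]$. Formally, the largest extension of $u$ which is subharmonic for all $\HH_e$ with $|e|\le1$ solves $\Delta A=|\mathbf dA|$. We approximate this equation, for $0<\eps\le\frac12$, by
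\begin{equation}\label{e:Bellman}
\Delta A=(1-\eps)\Big(\sqrt{\eps^4+|\mathbf dA|^2}-\eps^2\Big)\quad\text{in }\Sg,\qquad A=u\quad\text{on }\G .
\end{equation}
The equation has the form $\mathcal F(D^2A)=0$, where $\mathcal F$ is smooth, concave and uniformly elliptic, and $\mathcal F(0)=0$. Its linearization at $A$ is $\HH_*=\HH_{e_*}$, where
\[
e_*=\frac{(1-\eps)\,\mathbf dA}{\sqrt{\eps^4+|\mathbf dA|^2}},\qquad|e_*|\le1-\eps .
\]
Equation \eqref{e:Bellman} implies $0\le\Delta A\le|\mathbf dA|\le(1+2\eps)\Delta A+\eps^2$. In particular,
\begin{equation}\label{e:cone}
\Det A\le0,\qquad\HH_eA\ge-2\eps\Delta A-\eps^2\quad\text{whenever }|e|\le1 .
\end{equation}
It also gives
\begin{equation}\label{e:H*A}
\HH_*A=(1-\eps)\Big(\frac{\eps^4}{\sqrt{\eps^4+|\mathbf dA|^2}}-\eps^2\Big)\ge-\eps^2 .
\end{equation}

We recall what is needed from the Evans--Krylov theory for such an $\mathcal F$. In a smooth bounded domain the Dirichlet problem with smooth data has a solution which is smooth up to the boundary \cite[Chapter 17]{GT}. The estimates are local \cite{Sa,SS}: the $C^{2,\alpha}$ norm of the solution in the part of the domain lying in a ball of radius $\frac12$ is at most a constant times the sum of its supremum and the $C^3$ norm of the data in the concentric unit ball. The constant depends on the dimension, the ellipticity and the $C^3$ character of the boundary in that ball. Higher derivatives are then controlled by the Schauder estimates.

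\begin{lemma}\label{l:exist}
If $u$ is a bounded solution, then \eqref{e:Bellman} has a solution $A\in C^\infty(\overline\Sg)$ with $0<A\le\sup u$, whose first and second derivatives are bounded by $C_\eps(1+|x|)^3$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:local} all left invariant derivatives of $u$ are bounded. Therefore the Euclidean derivatives of order at most three of $\tilde u(x,t,z)=u(x,z)$ are $O((1+|x|)^3)$. Solve the equation with data $\tilde u$ in smooth bounded subdomains of $\Sg$ which coincide with $\Sg$ in larger and larger balls. The solutions lie between $0$ and $\sup u$. The paraboloid $\partial\Sg$ is uniformly smooth at unit scale, so the local estimates give a subsequential limit $A$ with the stated bounds. It is positive by the strong maximum principle.
\end{proof}

We fix such an $A=A^\eps$ and put $g_0^\eps=\partial_tA|_{\G}$. Let $H^\eps,S^\eps,M^\eps$ be the corresponding quantities \eqref{e:HSM}. By \eqref{e:frame}, on $\G$ we have
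\begin{equation}\label{e:boundary}
S^\eps=\D A+\frac x2\,\Delta_WA,\qquad H^\eps=\Delta_xA+\la x,\D A\ra+\frac{|x|^2}4\Delta_WA .
\end{equation}
The next Lemma is the key step. It relates $M^\eps$ to the extension.

\begin{lemma}\label{l:super}
Let $C_0=F'(\sup u)/n$. Then $\lap A+F(A)\le C_0\,\eps\,a$ in $\Sg$. Consequently,
\begin{equation}\label{e:M}
\Delta_WA\le M^\eps+C_0\,\eps\qquad\text{on }\G .
\end{equation}
\end{lemma}
\begin{proof}
Equation \eqref{e:Bellman} says that a concave function of $(\Delta A,\mathbf dA)$ vanishes. We apply to it the operator $\lap+2\partial_t$, which is elliptic and has no term of order zero. Concavity and Lemma~\ref{l:comm} give
\[
0\le(\lap+2\partial_t)\Delta A-\la e_*,(\lap+2\partial_t)\mathbf dA\ra=\HH_*(\lap A).
\]
Since $F$ is convex and increasing, \eqref{e:H*A} gives $\HH_*F(A)\ge F'(A)\HH_*A\ge-nC_0\eps^2$. Also $\HH_*a\le-n\eps$, because $\Delta_xa=-n$ and $\Delta_Wa=0$, $\D a=0$. Hence
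\[
w=\lap A+F(A)-C_0\,\eps\,a
\]
satisfies $\HH_*w\ge0$. It vanishes on $\partial\Sg$ by \eqref{e:main}, and $w\le C_\eps(1+t)^3$ by Lemma~\ref{l:exist}, since $|x|^2\le4t$.

Let $\varrho=(\Lambda^2+|W|^2)^{1/2}$ with $\Lambda\ge1$, and $\Psi=\varrho^3(2\varrho-|x|^2/4)$. In $\Sg$ we have $\Psi\ge\varrho^4$. The Hessian of $\Psi$ in $x$ is $-\frac12\varrho^3\,\mathrm{Id}$, and its other second derivatives are $O(\varrho^{5/2})$ uniformly in $\Lambda$. Thus $\HH_*\Psi\le-n\eps\varrho^3+C\varrho^{5/2}<0$ if $\Lambda$ is large. For $\delta>0$ the function $w-\delta\Psi$ has no interior maximum, is negative on $\partial\Sg$, and tends to $-\infty$ at infinity. So it is negative, and $\delta\to0$ gives $w\le0$.

It follows that $\partial_tw\le0$ on $\G$. There $\partial_tw=\triangle g_0^\eps+\Delta_WA+F'(u)g_0^\eps-C_0\eps$, which proves \eqref{e:M}.
\end{proof}

\begin{lemma}\label{l:barrier}
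We have $g_0^\eps\ge-Cu\,r^{-2}$, where $C$ depends only on $\G$ and $p$. On each compact set $g_0^\eps$ is bounded from above uniformly in $\eps$.
\end{lemma}
\begin{proof}
Let $q\in\G$. Suppose first that $q=0$ and $r(0)=1$. The polynomial
\[
B=u(0)+\la\nabla u(0),x\ra+\la Tu(0),z\ra-\Lambda u(0)\,\big(t+|z|^2-kt^2\big)
\]
is annihilated by $\Delta_x$, $\Delta_W$ and $\D$, so $\mathcal F(D^2B)=0$. On the bounded set $\Omega=\Sg\cap\{|W|<\frac1{4k}\}$ we have $t-kt^2\ge t/2$. By Lemma~\ref{l:local} and Taylor's formula we can choose $\Lambda$, depending only on $\G$ and $p$, such that $B\le u$ on $\partial\Omega\cap\G$ and $B\le0$ on the rest of $\partial\Omega$. The comparison principle gives $B\le A$ in $\Omega$. Equality holds at the origin, so $g_0^\eps(0)\ge-\Lambda u(0)$.

For general $q$, construct $B$ and $\Omega$ for $u^{q,r(q)}$ and transport them back by the dilation and translation. The transported function is still annihilated by $\Delta_x$, $\Delta_W$ and $\D$. The same comparison gives $g_0^\eps(q)\ge-\Lambda u(q)r(q)^{-2}$.

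For the upper bound let $P_0\in\partial\Sg$, and consider $\tilde u+(\sup u)|P-P_0|^2+\Lambda a$ for $P\in\Sg$, $|P-P_0|<1$. Since $\Delta a=-n$, this function is superharmonic for large $\Lambda$, locally uniformly in $P_0$. It dominates the subharmonic function $A$ on the boundary of this set and equals $A$ at $P_0$. Hence $g_0^\eps(P_0)\le\Lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:g0}}
\begin{proof}
By Lemma~\ref{l:barrier}, along a sequence $\eps\to0$ the functions $g_0^\eps$ converge weakly-$*$ in $L^\infty_{loc}$ to some $g_0\ge-Cu\,r^{-2}$. Then $H^\eps,S^\eps,M^\eps$ converge to $H,S,M$ as distributions.

By \eqref{e:boundary} and \eqref{e:M}, on $\G$ we have
\[
0\le\Delta A\le H^\eps-\la x,S^\eps\ra+\big(1+\tfrac14|x|^2\big)(M^\eps+C_0\eps).
\]
Testing with a fixed non-negative function shows that $\Delta A|_{\G}$ is bounded in $L^1_{loc}(\G)$ uniformly in $\eps$. Let $\xi:\G\to\R^{2n}$ be smooth. By \eqref{e:boundary},
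\[
\Delta_WA-2\la\xi,S^\eps\ra+|\xi|^2H^\eps=c_1\Delta_xA+2\la c',\D A\ra+c_2\Delta_WA,
\]
where $c_1=|\xi|^2$, $c'=\frac12|\xi|^2x-\xi$ and $c_2=1-\la\xi,x\ra+\frac14|\xi|^2|x|^2$. Since $c_1,c_2\ge0$ and $c_1c_2=|c'|^2$, the right-hand side equals $\frac12(c_1+c_2)\HH_eA$ with $|e|=1$. Using \eqref{e:cone} and \eqref{e:M} and letting $\eps\to0$, we obtain
\begin{equation}\label{e:xi}
M-2\la\xi,S\ra+|\xi|^2H\ge0
\end{equation}
in the sense of distributions.

Taking $\xi$ constant and $|\xi|\to\infty$ gives $H\ge0$, which completes a). Next take $\xi$ supported in a fixed ball, and test \eqref{e:xi} with a function equal to $1$ on that ball. As $H$ is locally bounded, the pairing of $S$ with $\xi$ is at most $C+C\|\xi\|_{L^2}^2$. Hence $S\in L^2_{loc}$, that is, $\nabla g_0\in L^2_{loc}$. By approximation \eqref{e:xi} now holds for all $\xi\in L^2_{loc}$. The choice $\xi=S/(H+\delta)$, $\delta>0$, yields
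\[
\int_{\G}\Big(\la\nabla g_0,\nabla\chi\ra-F'(u)g_0\chi\Big)\ge\int_{\G}\frac{\chi\,|S|^2}{H+\delta},\qquad0\le\chi\in C_c^\infty(\G).
\]
By mollification on the group and Fatou's lemma we may take $\chi=\psi(H+\delta)$. Letting $\delta\to0$ proves b).

For c), Lemma~\ref{l:Det}, the inequality $\Det A\le0$ and \eqref{e:cutoff} give
\begin{multline}\label{e:c1}
\int_{\G}\varphi_R\big(n|g^\eps|^2+2g_0^\eps F(u)\big)\\
\le2\int_{\G}\la J_{Tu}\nabla u,\nabla\varphi_R\ra+\frac C{R^2}\int_{B_{2R}}|\nabla u|^2+\frac C{R^4}\int_\Sg\varphi_{2R}|\nabla_xA|^2 .
\end{multline}
We integrate the last term by parts in $x$. On $\G$ we have $\la x,\nabla_xA\ra=\la x,\nabla u\ra-\frac12|x|^2g_0^\eps$, so
\[
\int_\Sg\varphi_{2R}|\nabla_xA|^2=\int_{\G}\varphi_{2R}\,u\Big(\tfrac12\la x,\nabla u\ra-\tfrac14|x|^2g_0^\eps\Big)-\int_\Sg\varphi_{2R}\,A\,\Delta_xA .
\]
By \eqref{e:cone}, $-\Delta_xA\le\eps\Delta A+\eps^2$. By Green's formula $\int_\Sg\varphi_{2R}\Delta A$ is bounded uniformly in $\eps$, because $A$ is bounded and its gradient on $\partial\Sg$ is locally bounded uniformly in $\eps$. Therefore \eqref{e:r} and a) give
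\[
\limsup_{\eps\to0}\int_\Sg\varphi_{2R}|\nabla_xA|^2\le C\int_{B_{4R}}\big(R\,r^{-2s-1}+R^2r^{-2s-2}\big)\le CR^2I(4R).
\]
Here we used $r\le5R$ on $B_{4R}$. Finally, $|\nabla u|^2\le Cr^{-2s-2}$, and the left-hand side of \eqref{e:c1} is weakly lower semicontinuous in $g_0^\eps$. This proves c).
\end{proof}

\section{The divergence formula}

\subsection{The formula}
On the space of tuples $\theta=(\theta_0,\dots,\theta_k)$ of vectors of $\R^{2n}$ we use the scalar product
\begin{equation}\label{e:product}
(\theta,\theta')=\sum_\mu\la\theta_\mu,\theta'_\mu\ra+\frac1n\Big\la\sum_\mu\gamma_\mu^t\theta_\mu,\ \sum_\mu\gamma_\mu^t\theta'_\mu\Big\ra ,
\end{equation}
with norm $\|\cdot\|$. For a solution $u$ and a function $g_0$ we put $\ell=\nabla u/u$ and define
\begin{gather}
m_\mu=g_\mu\ell-\frac1{\kappa+2}\gamma_\mu\gamma_g^t\ell,\qquad E_\mu=\nabla g_\mu-p\,m_\mu,\label{e:E}\\
\Q=\|E\|^2+p\,\frac{p_*-p}{2p_*}|g|^2|\ell|^2,\qquad Y=\sum_\mu g_\mu E_\mu-\frac{p_*-p}{2p_*}|g|^2\ell .\notag
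\end{gather}
Since $p\le p_*$, we have $\Q\ge0$ and $|Y|\le C|g|\,\Q^{1/2}$.

\begin{prop}\label{p:div}
For every solution $u$ and every smooth function $g_0$,
\begin{multline}\label{e:div}
\dv\Big(u^{1-p}\,Y+\kappa\,(u\nabla g_0-g_0\nabla u)\Big)\\
=u^{1-p}\Big[\Q+\frac1n\big(MH-|S|^2\big)\Big]-\frac\kappa s\big(n|g|^2+2g_0F(u)\big).
\end{multline}
\end{prop}
\begin{proof}
Since $\kappa+2=n+k+1$, relation \eqref{e:Cliff} gives
\[
\sum_\mu\gamma_\mu^tm_\mu=\frac n{\kappa+2}\gamma_g^t\ell,\qquad\sum_\mu g_\mu m_\mu=\frac{\kappa+1}{\kappa+2}|g|^2\ell .
\]
By the first identity, $(\theta,m)=\sum g_\mu\la\theta_\mu,\ell\ra$ for every $\theta$. Using the second one and the equality $\frac{p+1}2-p\frac{\kappa+1}{\kappa+2}=\frac{p_*-p}{2p_*}$, we find
\begin{gather*}
Y=\sum_\mu g_\mu\nabla g_\mu-\frac{p+1}2|g|^2\ell,\\
\Q=\sum_\mu|\nabla g_\mu|^2+\frac{|S|^2}n-2p\sum_\mu g_\mu\la\nabla g_\mu,\ell\ra+\frac{p(p+1)}2|g|^2|\ell|^2 .
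\end{gather*}
Write $F=F(u)$. The fields $T_\alpha$ commute with $\triangle$, so $\sum g_\mu\triangle g_\mu=-p|g|^2F/u-g_0M$. Also $\dv\ell=-F/u-|\ell|^2$. Differentiating the above expression for $Y$ we obtain
\[
u^{p-1}\dv(u^{1-p}Y)=\Q-\frac{|S|^2}n-g_0M-\frac{|g|^2F}{s\,u}.
\]
Now $-ng_0=H+F$ and $u^{1-p}F=n\kappa u$. Hence
\[
\dv(u^{1-p}Y)=u^{1-p}\Big[\Q+\frac1n\big(MH-|S|^2\big)\Big]+\kappa\,uM-\frac{n\kappa}s|g|^2 .
\]
It remains to substitute $uM=-\dv(u\nabla g_0-g_0\nabla u)-\frac2sg_0F$.
\end{proof}

\subsection{The case of equality}
Let $p=p_*$. The \emph{standard solutions} are the rescalings of
\[
U=N^{-\kappa/2},\qquad N=\big(1+\tfrac14|x|^2\big)^2+|z|^2 .
\]
After multiplication by $(n\kappa)^{\kappa/2}$ they are the functions of Theorem~\ref{t:Yamabe}.

\begin{prop}\label{p:rigid}
Let $p=p_*$ and let $u$ be a solution. Suppose $E=0$ for some negative $g_0\in L^\infty_{loc}$ with $\nabla g_0\in L^2_{loc}$. Then $u$ is a standard solution.
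\end{prop}
\begin{proof}
Put $h=u^{-2/\kappa}$ and $h_\mu=-\frac2\kappa u^{-p}g_\mu$, and let $\mathbf h=(h_0,\dots,h_k)$. Then $h_\alpha=T_\alpha h$, $h_0>0$, and
\begin{equation}\label{e:h}
\triangle h=\frac{\kappa+2}2\,\frac{|\nabla h|^2}h+2n .
\end{equation}
The equation $E=0$ reads
\begin{equation}\label{e:hmu}
\nabla h_\mu=\gamma_\mu\xi,\qquad\xi=\frac1{2h}\gamma_{\mathbf h}^t\nabla h .
\end{equation}
Taking $\mu=1$ shows that $\xi$ is smooth. Then $\triangle h_0=\dv\xi$ shows that $h_0$ is smooth. By \eqref{e:hmu}, $\nabla(|\mathbf h|^2/h)=0$. So, for a constant $\lambda>0$,
\begin{equation}\label{e:lambda}
|\mathbf h|^2=2\lambda h,\qquad\lambda\nabla h=\gamma_{\mathbf h}\xi,\qquad\lambda|\nabla h|^2=2h|\xi|^2 .
\end{equation}
Since $\la\nabla h,J_\alpha\gamma_{\mathbf h}^t\nabla h\ra=h_\alpha|\nabla h|^2$, equation \eqref{e:hmu} implies $T_\alpha(|\nabla h|^2/h)=0$. Thus $\triangle h_\alpha=0$ by \eqref{e:h}. On the other hand, $\triangle h_\alpha=\dv(J_\alpha\nabla h_0)=-nT_\alpha h_0$ by \eqref{e:divJ}. Hence $h_0$ and $\xi=\nabla h_0$ depend only on $x$. Then $\nabla T_\beta h_\alpha=0$, so the Hessian of $h$ in $z$ is constant.

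For a unit vector $c\in\R^k$ and $T_c=\sum c_\alpha T_\alpha$ we have $J_c\nabla T_ch=-\nabla h_0$. By \eqref{e:divJ} this gives $nT_c^2h=\triangle h_0$. Therefore $T_\alpha h_\beta=\lambda'\delta_{\alpha\beta}$ and $\triangle h_0=n\lambda'$ for a constant $\lambda'$. Applying $T_\alpha$ to the first equation in \eqref{e:lambda} gives $\lambda'h_\alpha=\lambda h_\alpha$. If $h_\alpha\equiv0$, then $\xi=0$ and $\nabla h=0$, contrary to \eqref{e:h}. So $\lambda'=\lambda$.

The divergence of the second equation in \eqref{e:lambda} is now $\lambda\triangle h=(k+1)|\xi|^2+n\lambda h_0$. Comparing with \eqref{e:h}, we arrive at
\[
|\nabla_xh_0|^2=\lambda(h_0-2),\qquad\Delta_xh_0=n\lambda\qquad\text{on }\R^{2n}.
\]
The Laplacian of the first equation gives $|\nabla_x^2h_0|^2=\frac12n\lambda^2=\frac1{2n}(\Delta_xh_0)^2$. Hence $\nabla_x^2h_0=\frac\lambda2\mathrm{Id}$. After a left translation, $h_0=2+\frac\lambda4|x|^2$. Then $\nabla h_\alpha=\frac\lambda2J_\alpha x=\nabla(\lambda z_\alpha)$, and after a central translation $h_\alpha=\lambda z_\alpha$. Finally, \eqref{e:lambda} gives
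\[
h=\frac\lambda2\Big[\Big(\frac2\lambda+\frac{|x|^2}4\Big)^2+|z|^2\Big],
\]
so $u=h^{-\kappa/2}$ is a rescaling of $U$.
\end{proof}

\subsection{The local integral estimate}

\begin{prop}\label{p:upper}
Let $u$ be a bounded solution and let $g_0$ be given by Theorem~\ref{t:g0}. For $R\ge r(0)$,
\[
\int_{B_R}u^{1-p}\Q\le\frac C{R^2}\,I(4R).
\]
\end{prop}
\begin{proof}
For a smooth $g_0$, multiply \eqref{e:div} by $\varphi=\varphi_R$ and integrate by parts, both on the left and in the term containing $M$. The resulting identity is of degree two in $(g_0,\nabla g_0)$, with smooth compactly supported coefficients. By approximation it holds for our $g_0$. Theorem~\ref{t:g0}~b), with $\psi=\varphi u^{1-p}$, and Theorem~\ref{t:g0}~c) then give
\begin{equation}\label{e:loc}
\int\varphi\,u^{1-p}\Q\le\int\la\nabla\varphi,\ \Theta-u^{1-p}Y\ra+\frac C{R^2}I(4R),
\end{equation}
where, with $b=\gamma_g^t\nabla u$,
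\[
\Theta=\frac{2\kappa}s(g_0\nabla u-b)-\kappa\,(u\nabla g_0-g_0\nabla u).
\]
By \eqref{e:E},
\begin{gather*}
\sum_\mu\gamma_\mu^t\nabla(ug_\mu)=u\sum_\mu\gamma_\mu^tE_\mu+\Big(1+\frac{np}{\kappa+2}\Big)b,\\
\nabla(ug_0)=uE_0+(p+1)g_0\nabla u-\frac p{\kappa+2}\,b .
\end{gather*}
We solve these equations for $b$ and $g_0\nabla u$, and use $u\nabla g_0=\nabla(ug_0)-g_0\nabla u$. The result is $\Theta=\sum C_\mu\nabla(ug_\mu)+O(u\|E\|)$, with constant matrices $C_\mu$. After one more integration by parts, \eqref{e:cutoff} bounds the integral on the right of \eqref{e:loc} by
\begin{multline*}
\frac C{R^2}\int_{B_{2R}}u|g|+C\int|\nabla\varphi|\big(u+u^{1-p}|g|\big)\Q^{1/2}\\
\le\frac12\int\varphi\,u^{1-p}\Q+\frac C{R^2}\int_{B_{2R}}\big(u|g|+u^{1+p}+u^{1-p}|g|^2\big).
\end{multline*}
We have $u\le r^{-s}$, $|g|\le Cu\,r^{-2}$ and $p\le3$. So each term in the last integrand is at most $Cr^{-2s-2}$.
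\end{proof}

\section{The standard solutions}

In this section $p=p_*$. On $\G$ we write $t=|x|^2/4$ and $Z=(1+t,z)$, so that $N=|Z|^2$. We put
\[
V=F'(U)=\frac{n(\kappa+2)}N,\qquad\omega=\frac{2Z}N-(1,0,\dots,0).
\]
Differentiating the family of standard solutions at $U$ gives the space
\[
\mathcal J=\operatorname{span}\big\{\,U\omega_\mu,\ \ UN^{-1}\la x,\gamma_Z\eta\ra\ :\ 0\le\mu\le k,\ \eta\in\R^{2n}\big\}
\]
of dimension $2n+k+1$. Its elements satisfy $\triangle w+Vw=0$ and $|w|\le CU$.

\subsection{The linearized equation}
The next Proposition can also be deduced from the stability theorem of \cite{ZY}. We give a direct proof.

\begin{prop}\label{p:nondeg}
If $\triangle w+Vw=0$ and $|w|\le CU$, then $w\in\mathcal J$.
\end{prop}
\begin{proof}
In the coordinates $(x,z)$ we have $\triangle=\Delta_x+\sum_\alpha\Omega_\alpha T_\alpha+t\Delta_z$, where $\Omega_\alpha=\la J_\alpha x,\nabla_x\ra$ are rotation fields. So $\triangle$ commutes with the projection on spherical harmonics of degree $l$ in $x$, and we may assume that $w$ has a single degree $l$. Then $w=\sum f_i(t,z)Y_i(x)$, where the $Y_i$ form an orthonormal basis of the homogeneous harmonic polynomials of degree $l$. The vector $f=(f_i)$ is smooth on $\{t\ge0\}$ and satisfies
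\begin{equation}\label{e:f}
t\Delta_Wf+(n+l)\partial_tf+\sum_\alpha\Omega_\alpha\partial_\alpha f+Vf=0 .
\end{equation}
Here the $\Omega_\alpha$ act as skew-symmetric matrices. We have $\|\sum\lambda_\alpha\Omega_\alpha\|\le l|\lambda|$, because $J_\lambda/|\lambda|$ generates a circle action whose weights in degree $l$ lie in $[-l,l]$. Interior estimates on dyadic annuli give $f=O(|W|^{-\kappa-l/2})$ and $\nabla_Wf=O(|W|^{-\kappa-l/2-1})$. This justifies the integrations by parts below, which are over the half-space $t>0$.

\smallskip\noindent\textbf{Case 1} [$l\ge2$]. Put $n'=n+l$, $\kappa'=\kappa+l$ and $\mathcal E=\int t^{n'}|\nabla_Wf|^2$. By \eqref{e:f},
\[
\mathcal E=\int t^{n'-1}\sum_\alpha\la f,\Omega_\alpha\partial_\alpha f\ra+\int t^{n'-1}V|f|^2 .
\]
Let $\hat f(t,\lambda)$ be the unitary Fourier transform in $z$. The first term is at most
\[
l\int t^{n'-1}|\lambda||\hat f|^2=-\frac{2l}{n'}\operatorname{Re}\int t^{n'}|\lambda|\la\hat f,\partial_t\hat f\ra\le\frac l{n'}\,\mathcal E .
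\]
(This is proved first for compactly supported $f$, and the resulting bound extends by cutting off.) The function $\Phi=N^{-\kappa'/2}$ solves $t\Delta_W\Phi+n'\partial_t\Phi=-n'\kappa'\Phi/N$, so
\[
\mathcal E-n'\kappa'\int t^{n'-1}\frac{|f|^2}N=\int t^{n'}\Phi^2|\nabla_W(f/\Phi)|^2\ge0 .
\]
Altogether, $n'\mathcal E\le\big(l+n\frac{\kappa+2}{\kappa+l}\big)\mathcal E$. If $\mathcal E>0$, then $l=2$ and both estimates are equalities. The second equality makes $f/\Phi$ constant. Then $\la f,\Omega_\alpha\partial_\alpha f\ra=0$, which contradicts the first. Hence $f=0$.

\smallskip\noindent\textbf{Case 2} [$l=1$]. Write $w=\la f,x\ra$ with $f\in\R^{2n}$, so that $\Omega_\alpha$ acts as $J_\alpha^t$. Let $(K\theta)_\mu=\theta_\mu+\frac1n\gamma_\mu\sum_\nu\gamma_\nu^t\theta_\nu$ be the operator which represents \eqref{e:product}, and let $df=(\partial_\mu f)_\mu$. Equation \eqref{e:f} takes the form
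\begin{equation}\label{e:l1}
\sum_\mu\partial_\mu\big(t^{n+1}(K\,df)_\mu\big)=-\frac{n+1}n\,t^nVf .
\end{equation}
The columns of the invertible matrix $P=UN^{-1}\gamma_Z$ correspond to elements of $\mathcal J$, so they solve \eqref{e:l1}. With $c_\mu=-(\kappa+2)Z_\mu/N$ we have $\partial_\mu P=UN^{-1}\gamma_\mu+c_\mu P$ and $\sum\gamma_\mu^t\partial_\mu P=-nUN^{-1}$. Hence $(K\,dP)_\mu=c_\mu P$.

Write $f=P\eta$ and $\theta_\mu=P\partial_\mu\eta$. Then $(K\,df)_\mu=c_\mu f+(K\theta)_\mu$. Subtracting the equations for $f$ and $P$ gives $\sum\partial_\mu(t^{n+1}(K\theta)_\mu)=-t^{n+1}\sum c_\mu\theta_\mu$. Therefore
\[
\sum_\mu\partial_\mu\big(t^{n+1}\la f,(K\theta)_\mu\ra\big)=t^{n+1}\Big((df,\theta)-\sum_\mu c_\mu\la f,\theta_\mu\ra\Big)=t^{n+1}\|\theta\|^2 .
\]
Integration shows that $\eta$ is constant, so $w\in\mathcal J$.

\smallskip\noindent\textbf{Case 3} [$l=0$]. The map $\omega$ takes the half-space $t>0$ onto the unit ball, and $1-|\omega|^2=4t/N$. We have $\la\nabla\omega_\mu,\nabla\omega_\nu\ra=N^{-1}(1-|\omega|^2)\delta_{\mu\nu}$, $(\triangle+V)U=2nU/N$ and $(\triangle+V)(U\omega_\mu)=0$. So, for any polynomial $\pi$,
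\[
(\triangle+V)\big(U\pi(\omega)\big)=\frac UN\,(\mathcal A\pi)(\omega),\qquad
\mathcal A=(1-|\omega|^2)\Delta_\omega-2n\,\omega\cdot\nabla_\omega+2n .
\]
Thus $w/U$ is orthogonal to every $\mathcal A\pi$ with respect to the finite measure $U^2N^{-1}dx\,dz$. Let $Y$ be a homogeneous harmonic polynomial of degree $j$ on $\R^{1+k}$. Modulo terms of lower degree, $\mathcal A$ multiplies $|\omega|^{2i}Y$ by
\[
-2i(2i+2j+k-1)-2n(2i+j-1).
\]
This number vanishes only for $(i,j)=(0,1)$. Hence every polynomial is the sum of some $\mathcal A\pi$ and a linear form. After subtracting an element of $\mathcal J$, the bounded function $w/U$ of $\omega$ is orthogonal to all polynomials, so it vanishes.
\end{proof}

\subsection{Isolation of the standard solutions}
The following result was proved for the Heisenberg group in \cite{Li}, and for the quaternionic one in \cite{LS}. We use their idea of combining the Green representation with the sign of the nonlinear remainder.

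\begin{prop}\label{p:isolated}
If solutions $u_j$ converge in $C^\infty_{loc}$ to a standard solution, then $u_j$ is a standard solution for all large $j$.
\end{prop}
\begin{proof}
Let $\Gr$ be the Green operator of $-\triangle$. Every solution satisfies $u=\Gr F(u)$. Indeed, $\Gr F(u)\le u$ by the maximum principle and monotone convergence. The difference is a non-negative harmonic function, hence a constant. This constant is zero because $\Gr1=\infty$. Since $U\le C|q|^{-2\kappa}$, we also get
\begin{equation}\label{e:recip}
\int uF(U)=\int UF(u)\le Cu(0)<\infty .
\end{equation}

We may assume that the limit is $U$. Suppose, along a subsequence, that no $u_j$ is standard. Fix a non-zero function $0\le\chi\in C_c^\infty(\G)$. The form $\int\chi vv'$ is positive definite on $\mathcal J$, whose elements are real analytic. By the inverse function theorem we may replace $u_j$ by rescalings, with parameters tending to the identity, so that $w_j=u_j-U$ satisfies
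\begin{equation}\label{e:orth}
\int\chi\,w_jv=0\qquad\text{for all }v\in\mathcal J .
\end{equation}
By convexity $R_j=F(u_j)-F(U)-Vw_j\ge0$, and
\begin{equation}\label{e:wj}
w_j=\Gr(Vw_j+R_j).
\end{equation}
The numbers $\delta_j=\int VU|w_j|>0$ and $\eps_j=\int UR_j$ are finite by \eqref{e:recip}. The function $w_j$ solves a linear equation whose potential tends to $V$ in $C^\infty_{loc}$. Hence $w_j/\delta_j$ is bounded in $C^\infty_{loc}$.

Multiply \eqref{e:wj} by $VU\omega_0$ and integrate. Since $\Gr(VU\omega_0)=U\omega_0$, Fubini's theorem gives $\int U\omega_0R_j=0$. As $1+\omega_0\le2N^{-1/2}$, it follows that
\[
\eps_j=\int(1+\omega_0)UR_j\le\frac{\eps_j}2+2\int_{\{N\le16\}}UR_j .
\]
On the compact set $\{N\le16\}$ we have $R_j\le Cw_j^2$, $|w_j|\le C\delta_j$ and $w_j\to0$. Therefore $\eps_j=o(\delta_j)$.

Let $\chi_R$ be the characteristic function of $\G\setminus B_R$. We have $\chi_RVU\le CR^{-1}(1+|q|)^{-Q-1}$, and so
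\begin{equation}\label{e:tail}
\Gr(\chi_RVU)\le CR^{-1}U .
\end{equation}
Together with \eqref{e:wj} this gives $\int\chi_RVU|w_j|\le CR^{-1}(\delta_j+\eps_j)$. Consequently, a subsequence of $w_j/\delta_j$ converges in $C^\infty_{loc}$ and in $L^1(VU\,dx\,dz)$ to a function $w$ with
\[
\int VU|w|=1,\qquad w=\Gr(Vw).
\]
Consider the operator $f\mapsto\chi_R\Gr(V\chi_Rf)$. By \eqref{e:tail}, for large $R$ it has norm at most $\frac12$ both on $L^1(VU\,dx\,dz)$ and with respect to the norm $\sup|f/U|$. The function $\chi_Rw$ differs from its image by $\chi_R\Gr(V(1-\chi_R)w)$, which is $O(U)$. Summing the Neumann series we obtain $|w|\le CU$. So $w\in\mathcal J$ by Proposition~\ref{p:nondeg}. Then \eqref{e:orth} forces $w=0$, a contradiction.
\end{proof}

\section{The Yamabe equation and the Liouville theorem}

We return to the full range $1<p\le p_*$. A solution will be called \emph{exceptional} if $p<p_*$, or if $p=p_*$ and it is not standard. Theorems~\ref{t:Yamabe} and \ref{t:Liouville} say that there are no exceptional solutions.

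\subsection{Bounded solutions}

\begin{lemma}\label{l:lower}
Let $u$ be a bounded exceptional solution and let $g_0$ be given by Theorem~\ref{t:g0}. There is $K\ge1$ such that $u(q)\ge\rho^{-s}$ implies
\[
\int_{B_{3K\rho}(q)}u^{1-p}\Q\ge\frac1K\,\rho^{\,Q-2s-4}.
\]
\end{lemma}
\begin{proof}
Suppose the inequality fails for $K=j$ at $(q_j,\rho_j)$, for every $j$. Let $(q_j',\rho_j')$ be given by Lemma~\ref{l:doubling}, and put
\[
u_j=u^{q_j',\rho_j'},\qquad g_{0,j}(q)=(\rho_j')^{s+2}g_0(q_j'\circ\delta_{\rho_j'}q).
\]
The density $u^{1-p}\Q$ has weight $2s+4$ under this scaling. Since $\rho_j'\le\rho_j$ and $Q-2s-4<0$, we get
\[
u_j(0)=1,\qquad u_j\le2^s\ \text{ on }B_j,\qquad\int_{B_j}u_j^{1-p}\Q_j\le\frac1j .
\]
A subsequence of $u_j$ converges in $C^\infty_{loc}$ to a solution $u_\infty$. The bounds in Theorem~\ref{t:g0}~a) are scale invariant, and the regularity scale of $u_j$ is at least $\frac12$ on $B_{j-1}$. So we may assume that $g_{0,j}$ converges weakly-$*$ in $L^\infty_{loc}$ to a function $g_{0,\infty}\le-F(u_\infty)/n$.

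If $p<p_*$, then $\Q_j\ge cF(u_j)^2|\nabla u_j|^2/u_j^2$ with $c>0$. Thus $u_\infty$ is constant, which is impossible. Let $p=p_*$. The tensor $E$ is linear in $g$, so it vanishes, as a distribution, for the pair $(u_\infty,g_{0,\infty})$. In particular $\nabla g_{0,\infty}\in L^\infty_{loc}$. By Proposition~\ref{p:rigid}, $u_\infty$ is standard. By Proposition~\ref{p:isolated}, $u_j$ is standard for large $j$. Then so is $u$, a contradiction.
\end{proof}

\begin{prop}\label{p:bounded}
There are no bounded exceptional solutions.
\end{prop}
\begin{proof}
Let $u$, $g_0$ and $K$ be as in Lemma~\ref{l:lower}. Let $R\ge\max\{1,r(0)\}$ and $0<\vartheta\le(3K+1)^{-1}$. For $\rho\le\vartheta R$ put
\[
\Sigma_\rho=\{q\in B_R:\ \rho/2<r(q)\le\rho\}.
\]
By the definition of $r$, each $q\in\Sigma_\rho$ lies within distance $\rho$ of a point where $u\ge\rho^{-s}$. Hence the integral of $u^{1-p}\Q$ over $B_{(3K+1)\rho}(q)\subset B_{2R}$ is at least $K^{-1}\rho^{Q-2s-4}$. Integrating over $q\in\Sigma_\rho$ and using Fubini's theorem, we get
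\[
|\Sigma_\rho|\,\rho^{Q-2s-4}\le C\rho^Q\int_{B_{2R}}u^{1-p}\Q .
\]
By Proposition~\ref{p:upper} this implies $\int_{\Sigma_\rho}r^{-2s-2}\le C\rho^2R^{-2}I(8R)$. We sum over $\rho=2^{-i}\vartheta R$, $i\ge0$. The remaining part of $B_R$, where $r>\vartheta R$, contributes at most $C\vartheta^{-2s-2}R^{Q-2s-2}$ to $I(R)$, and $Q-2s-2=2(\kappa-s)\le0$. Thus
\[
I(R)\le C_1\vartheta^2\,I(8R)+C(\vartheta),
\]
where $C_1$ does not depend on $\vartheta$ or $R$.

Choose $\vartheta$ so that $C_1\vartheta^2\le\frac128^{-Q}$. Since $u$ is bounded, $r$ has a positive lower bound and $I(R)\le CR^Q$. Iterating $i$ times gives $I(R)\le C2^{-i}R^Q+2C(\vartheta)$. So $I$ is bounded. Letting $R\to\infty$ in Proposition~\ref{p:upper}, we find $\Q=0$. This contradicts Lemma~\ref{l:lower}.
\end{proof}

\subsection{Proof of Theorems~\ref{t:Yamabe} and \ref{t:Liouville}}
\begin{proof}
Let $u$ be any solution. Lemma~\ref{l:doubling} with $K=j$ gives rescalings $u_j$ of $u$ such that $u_j(0)=1$ and $u_j\le2^s$ on $B_j$. A subsequence converges in $C^\infty_{loc}$ to a bounded solution. For $p<p_*$ this contradicts Proposition~\ref{p:bounded}, which proves Theorem~\ref{t:Liouville}. For $p=p_*$ the same Proposition shows that the limit is standard. By Proposition~\ref{p:isolated} some $u_j$ is standard, and therefore so is $u$. This proves Theorem~\ref{t:Yamabe}.
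\end{proof}

\end{document}
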